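\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_{\mathrm a}}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\CS}{\mathcal S}
\newcommand{\CA}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\ii}{\mathbf i}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\oH}{\mathrm H}
\newcommand{\oW}{\mathrm W}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\cf}{\emph{cf.}~}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title[Coinvariants and localization]{Coinvariants and localization for actions of Nash groups}
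\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E41, 14P20, 46F10, 14L30}
\keywords{Nash group, Schwartz homology, Hausdorffness, invariant distribution, localization principle}

\begin{abstract}
We show that an affine Nash group is compact if and only if the coinvariant space of Schwartz functions is Hausdorff for each of its Nash actions. We also realize every linear system of differential equations with polynomial coefficients by an algebraic group action on an affine space. From this we deduce that Bernstein's localization principle is false over the real numbers.
\end{abstract}

\maketitle

\section{Introduction}

Our terminology for Nash groups follows \cite{Sun, FS}, and that for Schwartz functions follows \cite{AG1}. In particular, a Nash manifold or a Nash group is called affine if it admits a Nash embedding into some $\R^n$. Let $G$ be a Nash group with Lie algebra $\g$. Let $X$ be a Nash $G$-manifold, namely, a Nash manifold with a Nash action of $G$. The space $\CS(X)$ of complex valued Schwartz functions on $X$ is a smooth Fr\'echet representation of $G$.

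\begin{dfn}
Let $V$ be a smooth Fr\'echet representation of $G$, and let $\chi$ be a locally constant character of $G$. The coinvariant space is
\[
  V_{G,\chi}:=V\Big/\Big(\g V+\sum_{g\in G}(g-\chi(g))V\Big),
\]
with the quotient topology. It is written $V_G$ when $\chi$ is trivial.
\end{dfn}

For almost linear $G$, the space $V_G$ is the zeroth Schwartz homology of Chen and Sun \cite{CS}. The continuous dual of $\CS(X)_{G,\chi}$ is the space of $(G,\chi)$-equivariant tempered distributions on $X$.

The structure theory of Nash groups in \cite{Sun} and \cite{FS} is motivated by the study of smooth representations, where one wants to argue geometrically, as one does for $p$-adic groups. Two facts are in constant use in the $p$-adic case. First, invariant distributions separate the points of the coinvariant space. Second, equivariant distributions may be studied one fibre at a time along an invariant map. This paper decides whether these two facts hold for Nash actions.

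Over $\R$, the first fact means that $\CS(X)_G$ is Hausdorff. Aizenbud, Gourevitch, Kr\"otz and Liu proved this for algebraic actions with finitely many orbits \cite[Theorem C]{AGKL}. Aizenbud and Carmeli proved that the relative Schwartz de Rham complex of every Nash submersion has Hausdorff homology \cite{AC}. For recent work on the homology of the Weil representation, see \cite{GX}. To our knowledge, it has not been decided whether Hausdorffness is a general property of algebraic actions. Our first theorem determines the groups for which it is.

\begin{thm}\label{main1}
Let $G$ be an affine Nash group. The following are equivalent.

(a) The group $G$ is compact.

(b) The space $\oH_k(\g;\CS(X))$ is Hausdorff for all $k\geq 0$ and all Nash $G$-manifolds $X$.

(c) The space $\CS(X)_G$ is Hausdorff for all affine Nash $G$-manifolds $X$.
\end{thm}

The substance is that (c) implies (a), and the counterexamples are algebraic. For every algebraic group $\mathsf G$ over $\R$ such that $\mathsf G(\R)$ is non-compact, we construct a smooth quasi-projective $\mathsf G$-variety whose real locus violates (c). For $\Ga$ and $\Gm$ it is a projective fourfold.

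The second fact is Bernstein's localization principle \cite[Section 1.4]{Be}. It implies that if no fibre of an invariant map supports a non-zero equivariant distribution, then all equivariant distributions vanish. Aizenbud, Gourevitch and Sayag proved the archimedean analogue when the group is reductive and the map is affine \cite[Theorem 4.0.1]{AG2}. As recorded in \cite[Section 1.3]{AG2}, a general archimedean version had been formulated, but was left without proof. Our second theorem shows that it is false, both for tempered distributions and for arbitrary ones.

\begin{thm}\label{main2}
There exist a solvable linear algebraic group $\mathsf G$, a character $\chi:\mathsf G\rightarrow\{\pm1\}$, and an algebraic action of $\mathsf G$ on an affine space $\mathbb A^d$ which fixes the first coordinate function $s$, all defined over $\Q$, with the following properties, where $G:=\mathsf G(\R)$.

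(a) For each $s_0\in\R$, every $(G,\chi)$-equivariant distribution on $\R^d$ which is supported in the hyperplane $s=s_0$ is zero.

(b) There is a non-zero compactly supported $(G,\chi)$-equivariant distribution on $\R^d$.
\end{thm}

Note that the distributions in (a) may involve transversal derivatives of any order. Theorem \ref{main2} rests on a universality theorem. Write $\oW_n$ for the algebra of differential operators on $\R^n$ with real polynomial coefficients ($n\geq 1$). For an $m\times l$ matrix $P$ over $\oW_n$, give $\Coker P:=\CS(\R^n)^m/P\,\CS(\R^n)^l$ the quotient topology.

\begin{thm}\label{main3}
Let $P$ be a matrix over $\oW_n$.

(a) There exist a solvable real linear algebraic group $G$ acting algebraically on some $\R^d$, and a character $\chi:G\rightarrow\{\pm1\}$, such that $\CS(\R^d)_{G,\chi}\cong\Coker P$ as topological vector spaces.

(b) There exists a unipotent algebraic subgroup $N$ of some $\GL_d(\R)$, nilpotent of class at most two, such that $\Coker P$ is a topological direct summand of $\CS(\R^d)_N$.

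If $P$ has rational coefficients, then these data are defined over $\Q$ and are computable from $P$.
\end{thm}

\begin{cor}\label{main4}
(a) There is a unipotent algebraic subgroup of some $\GL_d(\R)$, defined over $\Q$ and with Lie algebra $\n$, such that $\n\,\CS(\R^d)$ is not closed in $\CS(\R^d)$.

(b) For actions and characters as in Theorem \ref{main3} (a) which are defined over $\Q$, no algorithm decides whether $\CS(\R^d)_{G,\chi}$ is Hausdorff, and no algorithm decides whether a non-zero $(G,\chi)$-equivariant distribution exists.
\end{cor}

We do not settle whether $\CS(X)_G$ is Hausdorff when a reductive group acts on a smooth variety which is affine in the sense of algebraic geometry.

Several classical ideas enter the proofs. Section \ref{secfour} uses the small denominators of a Liouville rotation, which is placed in the holonomy of a cycle of rational curves, as in the work of Ueda \cite{Ue}. Section \ref{secreal} uses the linearization trick of Higman \cite{Hi}, and an operator of Mizohata type (\cf \cite[Chapter 26]{Ho}). The translation of Diophantine equations into differential equations is known from \cite{Ad, DL}.

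\section{Preliminaries on coinvariants}

We collect a few standard facts in this section. Algebraic groups and varieties are defined over $\R$ and are written in sans-serif letters. We write $\ii:=\sqrt{-1}$, and $\T$ for the unit circle in $\C$.

Let $V$ be a smooth Fr\'echet representation of a Nash group $G$. The formula
\[
  (\exp\xi-1)v=\xi\int_0^1\exp(t\xi)v\,dt\qquad(\xi\in\g,\ v\in V)
\]
shows that $G$ acts on $\oH_0(\g;V)=V/\g V$ through the finite group $G/G^\circ$. Averaging over this group gives the following lemma.

\begin{lem}\label{summand}
The space $V_{G,\chi}$ is a topological direct summand of $V/\g V$. If $G_1$ is an open subgroup of $G$, then $V_G$ is a topological direct summand of $V_{G_1}$.
\end{lem}

\begin{lem}\label{range}
Let $D:V\rightarrow V'$ be a continuous linear map of Fr\'echet spaces. Assume that there are a continuous seminorm $\|\cdot\|$ on $V$ and a sequence $u_n\in V$ such that $Du_n\rightarrow0$, and $\|u_n-h\|\geq1$ for all $n$ and all $h\in\ker D$. Then $V'/DV$ is not Hausdorff.
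\end{lem}
\begin{proof}
If $DV$ were closed, the open mapping theorem would imply that $u_n\rightarrow0$ in $V/\ker D$.
\end{proof}

\begin{prp}\label{compact}
If $G$ is compact, then $\oH_k(\g;V)$ is Hausdorff for all $k$.
\end{prp}
\begin{proof}
Averaging over $G^\circ$ gives a topological decomposition $V=V^{G^\circ}\oplus V'$. The Casimir element of an invariant inner product on $\g$ is invertible on $V'$, its inverse being the action of the Green function of $G^\circ$, which is integrable. It also acts by zero on $\oH_k(\g;V')$. Hence $\oH_k(\g;V')=0$, and $\oH_k(\g;V)=\oH_k(\g;\R)\otimes V^{G^\circ}$.
\end{proof}

The next result is a case of Shapiro's lemma (\cf \cite{CS}). We include a proof, since $\mathsf G$ need not be linear.

\begin{prp}\label{induce}
Let $\mathsf G$ be an algebraic group with Lie algebra $\g$. Let $\mathsf H$ be an algebraic subgroup isomorphic to $\Ga$ or $\Gm$, on which $\det\mathrm{Ad}_{\g}$ is trivial. Let $\mathsf X$ be a smooth projective $\mathsf H$-variety. Then $\mathsf X':=\mathsf G\times^{\mathsf H}\mathsf X$ is a smooth quasi-projective $\mathsf G$-variety. If $\CS(\mathsf X'(\R))_{\mathsf G(\R)}$ is Hausdorff, then so is $\CS(\mathsf X(\R))_{\mathsf H(\R)}$.
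\end{prp}
\begin{proof}
The variety $\mathsf G/\mathsf H$ is quasi-projective \cite[Corollary 2.3]{FS}, and the torsor $\mathsf G\rightarrow\mathsf G/\mathsf H$ is Zariski locally trivial. By \cite[Corollary 1.6]{MFK}, $\mathsf X$ embeds equivariantly in the projective space of a representation of $\mathsf H$. Thus $\mathsf X'$ is a smooth closed subvariety of a projective bundle over $\mathsf G/\mathsf H$. Denote the real loci by $G,H,X,X'$. Then $X'=G\times^HX$.

Let $G$ act on $\CS(G\times X)$ by left translation in the first variable, and let $H$ act by $(hF)(g,x):=F(gh,h^{-1}x)$. Consider
\[
  \CS(X')\stackrel{p}{\longleftarrow}\CS(G\times X)\stackrel{p'}{\longrightarrow}\CS(X),
\]
where $p$ is integration over $H$, and $p'$ is integration over $G$ with respect to a left Haar measure. The map $p$ is $G$-equivariant and $H$-invariant. The map $p'$ is $G$-invariant, and it is $H$-equivariant by the assumption on $\mathrm{Ad}_\g$.

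The map $p$ is surjective, and its kernel maps to zero in $\CS(G\times X)_H$. Indeed, a tempered partition of unity \cite[Section 5]{AG1} reduces both assertions to the case of a trivial $H$-bundle. There the first is clear. The second follows by taking a primitive along $H$, after using $-1$ to move the support into $\R_{>0}$ if $H=\R^\times$. Therefore $p(F)\mapsto p'(F)$ is a well defined linear map $\CS(X')_G\rightarrow\CS(X)_H$.

Let $f\in\CS(X)$ be annihilated by all $H$-invariant distributions. Take $F\in C_c^\infty(G\times X)$ with $p'(F)=f$. If $T$ is a $G$-invariant distribution on $X'$, then $T\circ p=S\circ p'$ on $C_c^\infty(G\times X)$ for an $H$-invariant distribution $S$ on $X$. Hence $T(p(F))=0$. If $\CS(X')_G$ is Hausdorff, it follows that $p(F)$ vanishes in $\CS(X')_G$, and so $f$ vanishes in $\CS(X)_H$.
\end{proof}

\section{A projective fourfold}\label{secfour}

This section is devoted to the following theorem.

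\begin{thm}\label{fourfold}
There is a smooth projective fourfold $\mathsf X$ with algebraic actions of $\Ga$ and $\Gm$ such that neither $\CS(\mathsf X(\R))_{\R}$ nor $\CS(\mathsf X(\R))_{\R^\times}$ is Hausdorff.
\end{thm}

The real locus will contain four circles of fixed points, joined cyclically by families of orbits. One turn around the cycle rotates the circles by a Liouville angle. Invariant functions are then constant on the circles, while some almost invariant functions are not.

Fix $\lambda\in\T$, not a root of unity, and an infinite set $\mathcal N$ of positive integers, such that
\begin{equation}\label{liouville}
  \lim_{n\in\mathcal N,\ n\rightarrow\infty}n^k|\lambda^n-1|=0\qquad\textrm{for all }k.
\end{equation}
For example, take $\lambda=\exp(2\pi\ii\sum_{r\geq1}10^{-r!})$ and $\mathcal N=\{10^{r!}\mid r\geq 1\}$. Choose $\mu$ with $\mu^2=\lambda$. For $x=(x_1,x_2)$ put
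\[
  \ell(x):=x_1+\mu x_2,\quad\bar\ell(x):=x_1+\bar\mu x_2,\quad q:=\ell\bar\ell,\quad\rho:=\ell/\bar\ell.
\]
Then $q$ is a positive definite quadratic form, and $\rho:\PP^1(\R)\rightarrow\T$ is a diffeomorphism. For the standard basis $\mathbf e_1,\mathbf e_2$ of $\R^2$ we have $q(\mathbf e_1)=q(\mathbf e_2)=1$, $\rho(\mathbf e_1)=1$ and $\rho(\mathbf e_2)=\lambda$. In this section the indices $i,j$ run through $\{1,2\}$, and a complex valued function in a list of real functions stands for its real and imaginary parts.

Let $\mathsf T$ be the affine conic with real locus $\T$, and let $\zeta$ be its complex coordinate. Let $K$ be the function field of $\PP^3\times\mathsf T$, where $\PP^3$ has coordinates $[x:y]=[x_1:x_2:y_1:y_2]$. The group $\Gm$ acts by scaling $x$. Its field of invariants is the function field of $\mathsf Y:=\PP^1\times\PP^1\times\mathsf T$, with coordinates $([x],[y],\zeta)$. Put
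\[
  v:=\frac{y_1y_2}{q(x)^2},\quad v':=\frac{x_1x_2}{q(y)^2},\quad\gamma:=vv'x_1^3y_1,\quad\zeta_1:=\rho(x)\zeta,\quad\zeta_2:=\zeta.
\]
The element $\gamma\in K$ has $\Gm$-weight one. So the substitutions $x\mapsto x/(1-b\gamma)$ define a birational action of $\Ga$, whose vector field is $\gamma$ times that of $\Gm$.

We use four birational models $\mathsf U_i$, $\mathsf U_j'$ of $K$. Each is a copy of $\mathbb A^3\times\mathsf T$, with coordinates
\[
  \mathsf U_i:\ \Big(\frac{x_1}{y_i},\frac{x_2}{y_i},vy_i^2;\,\zeta_i\Big),\qquad
  \mathsf U_j':\ \Big(\frac{y_1}{x_j},\frac{y_2}{x_j},v'x_j^2;\,\zeta\Big).
\]
The $\Gm$-weights are $(1,1,-4;0)$ and $(-1,-1,4;0)$. Write $C_i$ and $C_j'$ for the circles $\{0\}\times\T$ in these models.

Finally, put $e_{ij}:=y_iy_j/q(y)$ and $e'_{ij}:=x_ix_j/q(x)$. With $m$ running through the monomials of degree four in two variables, put
\[
  w_m:=\frac{v\,m(x)}{q(y)}=e_{12}\frac{m(x)}{q(x)^2},\qquad w'_m:=\frac{v'\,m(y)}{q(x)}=e'_{12}\frac{m(y)}{q(y)^2}.
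\]
Define two tuples of invariant rational functions by
\[
  \pi:=(e_{ij},\,w_m,\,e_{ii}\zeta_i),\qquad\pi':=(e'_{ij},\,w'_m,\,\zeta).
\]
Both are regular at all points of the compact manifold $Y:=\mathsf Y(\R)$.

\begin{prp}\label{model}
There is a smooth projective model $\mathsf X$ of $K$ on which $\Ga$ and $\Gm$ act regularly, and which has the following properties.

(a) The birational maps from $\mathsf U_i$ and $\mathsf U'_j$ to $\mathsf X$ are local isomorphisms at all points of $C_i$ and $C_j'$, respectively.

(b) Let $\Omega$ and $\Omega'$ be the open subsets of $X:=\mathsf X(\R)$ where $\pi$ and $\pi'$ are regular, respectively. Then $X=\Omega\cup\Omega'$, $C_i\subset\Omega$ and $C'_j\subset\Omega'$.
\end{prp}
\begin{proof}
Consider the following list of functions, homogeneous of degree one in $(x,y)$:
\[
  \Sigma:\quad x_j,\quad y_i,\quad vy_i^3,\quad v'x_j^3,\quad y_i\zeta_i,\quad\ell(x)\zeta.
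\]
On $\mathsf U_1$ normalize $y_1=1$. Then $y_2=vq(x)^2$, the function $q(y)$ equals $1$ on $C_1$, and
\[
  y_2\zeta_2=v\,\ell(x)\bar\ell(x)^3\zeta_1,\qquad\ell(x)\zeta=\bar\ell(x)\zeta_1.
\]
On $\mathsf U_2$ normalize $y_2=1$. Then $y_1=vq(x)^2$ and $y_1\zeta_1=v\,\ell(x)^3\bar\ell(x)\zeta$. On $\mathsf U_j'$ normalize $x_j=1$. Then $x_{3-j}=v'q(y)^2$, and $\ell(x)$, $\bar\ell(x)$ are units along $C_j'$. In all cases, $\gamma$ and the members of $\Sigma$ are regular along the circle, and the coordinates of the model are regular functions of the members of $\Sigma$ there. Moreover, $\pi$ is regular along $C_i$, and $\pi'$ is regular along $C'_j$.

Each $f\in\Sigma$ is homogeneous in $x$ of some degree $d(f)\leq5$. Let $V$ be the real span of the functions $f\gamma^k$, where $f\in\Sigma$ and $0\leq k\leq5-d(f)$. It is a representation of $\Gm$. It is also a representation of $\Ga$, through
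\[
  F(x,y,\zeta)\mapsto(1-b\gamma)^5\,F\Big(\frac{x}{1-b\gamma},y,\zeta\Big).
\]
The closure of the image of the rational map to $\PP(V^*)$ is therefore a projective model of $K$ on which both groups act. By the first paragraph, it satisfies (a).

We use functorial resolution of singularities, which is projective, is an isomorphism over the smooth locus, and is compatible with algebraic group actions (\cf \cite[Theorem 3.36 and Proposition 3.9.1]{Ko}). It gives a smooth projective model $\mathsf X_1$ with the same properties. Let $\mathcal I$ and $\mathcal I'$ be the base ideals on $\mathsf X_1$ of the rational maps $[1:\pi]$ and $[1:\pi']$, locally generated by coprime homogeneous coordinates. They are stable under both groups, and $\mathcal I+\mathcal I'$ is the unit ideal along the four circles. Blow up $\mathcal I+\mathcal I'$ and resolve again. The resulting model $\mathsf X$ still satisfies (a).

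In each local ring of $\mathsf X$, the ideal generated by $\mathcal I+\mathcal I'$ is principal. Hence it is generated by one element of $\mathcal I$ or of $\mathcal I'$, and so $[1:\pi]$ or $[1:\pi']$ is regular at that point. Since $\mathsf X$ is smooth, the real points of a non-empty Zariski open set are dense in $X$. Thus $\pi$ and $\pi'$ are bounded on a dense subset of $X$. Consequently, at a real point, regularity of $[1:\pi]$ implies that of $\pi$, and likewise for $\pi'$. This proves (b).
\end{proof}

Let $\xi$ be the vector field on $X$ which generates the action of $\Ga$ or of $\Gm$.

\begin{lem}\label{constant}
If $h\in C^\infty(X)$ and $\xi h=0$, then $h$ is constant on $C_1'$.
\end{lem}
\begin{proof}
In both cases $h$ is invariant under $\R_{>0}\subset\Gm(\R)$. Write $h_i$ and $h'_j$ for its restrictions to $C_i$ and $C_j'$, viewed as functions on $\T$. Consider the orbit
\[
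  a\mapsto([a\mathbf e_j:\mathbf e_i],\zeta)\qquad(a>0).
\]
Along it, $\PP^3\times\mathsf T$ is locally isomorphic to both $\mathsf U_i$ and $\mathsf U_j'$. In these models the orbit reads $(a\mathbf e_j,0;\zeta_i)$ and $(a^{-1}\mathbf e_i,0;\zeta)$. By Proposition \ref{model} (a) and equivariance, it maps to an orbit in $X$ which joins $C_i$ to $C_j'$. Hence
\[
  h_1(\zeta)=h'_1(\zeta),\qquad h_1(\lambda\zeta)=h'_2(\zeta),\qquad h'_1(\zeta)=h_2(\zeta)=h'_2(\zeta).
\]
So $h_1'(\lambda\zeta)=h_1'(\zeta)$. The lemma follows since $\lambda$ is not a root of unity.
\end{proof}

We now construct almost invariant functions. Let $\CA\subset C^\infty(Y)$ be the algebra of all $F\circ\pi$, where $F$ is a smooth function on the Euclidean target of $\pi$. Define $\CA'$ similarly by using $\pi'$. Put $Q:=\PP^1(\R)\times\PP^1(\R)$, and regard functions on $Q$ as functions on $Y=Q\times\T$. In $Q$, let $E_i$ be the circle $[y]=[\mathbf e_i]$, let $E'_j$ be the circle $[x]=[\mathbf e_j]$, and let $p_{ij}$ be their intersection point. We call the four points $p_{ij}$ the nodes. The functions $\eta:=e_{12}$ and $\eta':=e'_{12}$ define $E:=E_1\cup E_2$ and $E':=E_1'\cup E_2'$, and they are local coordinates at each node.

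Let $\kappa_1,\kappa_2$ be real smooth functions of $[y]$ with disjoint supports, such that $\kappa_i=1$ near $E_i$. Let $\kappa_1',\kappa'_2$ be similar functions of $[x]$. Since $(e_{ij})$ embeds $\PP^1(\R)$, we have $\kappa_i\in\CA$, and likewise $\kappa'_j\in\CA'$.

\begin{lem}\label{flat}
Every smooth function on $Y$ which is flat along $E\times\T$ belongs to $\CA$. The same holds for $E'$ and $\CA'$.
\end{lem}
\begin{proof}
Write the function as $F([y],\rho(x),\zeta)$, where $F\in C_c^\infty(\PP^1(\R)\times\C^2)$ is flat along $y_1y_2=0$. Then $F([y],z/e_{12},z'/e_{22})$ extends by zero to a smooth function of $([y],z,z')$. Substitute $z=e_{12}\rho(x)$, which is a linear combination of the $w_m$, and $z'=e_{22}\zeta$. The proof for $\CA'$ is the same, with no division needed for $\zeta$.
\end{proof}

\begin{lem}\label{split}
Let $\tau$ be a real smooth function on $Q$ which vanishes at the nodes. Then $\tau=f'-f$ for some real smooth functions $f,f'$ on $Q$ with $f\in\CA$ and $f'\in\CA'$.
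\end{lem}
\begin{proof}
For integers $0\leq a\leq b$ with $b\geq1$, the function
\[
  \kappa_i\,\eta^b\,\frac{x_{3-j}^a\,x_j^{4b-a}}{q(x)^{2b}}
\]
is $\kappa_i$ times a homogeneous polynomial of degree $b$ in $w=(w_m)$. At $p_{ij}$ it equals $(\eta')^a\eta^b$ plus terms of higher order. At $p_{i,3-j}$ it vanishes to order $5b-a>a+b$, and it is zero near the other two nodes. For $a>b\geq 0$ there are symmetric functions, formed with $\kappa_j'$ and $w'=(w'_m)$.

By induction on the total degree $a+b$, these functions remove the Taylor series of $\tau$ at all four nodes simultaneously. Only finitely many of them have a given degree in $w$ or $w'$. Hence we get real formal power series $F_i$, $F_j'$ such that
\[
  r:=\tau-\sum_i\kappa_iF_i(w)-\sum_j\kappa_j'F_j'(w')
\]
has zero Taylor series at the nodes. By Borel's lemma we may take $F_i$ and $F_j'$ to be smooth functions. Then $r$ is smooth, and flat at the nodes.

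Take a real smooth function $\theta$ on $\R^2\setminus\{0\}$, homogeneous of degree zero, such that $\theta(\eta,\eta')$ is $0$ for $|\eta|\leq|\eta'|$ and is $1$ for $|\eta|\geq2|\eta'|$. Then $\theta(\eta,\eta')r$ is smooth and flat along $E$, and $(1-\theta(\eta,\eta'))r$ is smooth and flat along $E'$. Lemma \ref{flat} finishes the proof.
\end{proof}

\begin{lem}\label{almost}
There are $g_n\in\CA$ and $g_n'\in\CA'$ ($n\in\mathcal N$) such that $g_n-g_n'\rightarrow0$ in $C^\infty(Y)$, and $g'_n(p_{11},\zeta)=c_n\zeta^n$ for some $c_n\in\T$.
\end{lem}
\begin{proof}
Take $\tau$ as in Lemma \ref{split} such that $e^{\ii\tau}=\rho(x)/\rho(\mathbf e_j)$ near $p_{1j}$, and $\tau=0$ near $p_{2j}$. Write $\tau=f'-f$ as in that lemma, and put
\[
  \phi_i:=\zeta_ie^{\ii f},\qquad\phi':=\zeta e^{\ii f'}.
\]
Near $\{p_{ij}\}\times\T$ we have $\phi_i=\phi'$, except that $\phi_1=\lambda\phi'$ near $\{p_{12}\}\times\T$. Shrink the cutoff functions so that these identities hold on the supports of the $\kappa_i\kappa_j'$. Put $\kappa:=\kappa_1+\kappa_2$, $\kappa':=\kappa_1'+\kappa_2'$, $\Phi_n:=\kappa_1\phi_1^n+\kappa_2\phi_2^n$, and
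\[
  g_n:=\Phi_n+(1-\kappa)\kappa'(\phi')^n,\qquad g_n':=\kappa'(\phi')^n+(1-\kappa')\Phi_n.
\]
Since $e_{ii}$ has no zero on the support of $\kappa_i$, we have $\Phi_n\in\CA$. Also $\phi'\in\CA'$. Thus $g_n\in\CA$ and $g'_n\in\CA'$ by Lemma \ref{flat}. Finally,
\[
  g_n-g_n'=\kappa'\Phi_n-\kappa\kappa'(\phi')^n=(\lambda^n-1)\,\kappa_1\kappa_2'\,(\phi')^n.
\]
As $|\phi'|=1$, the $C^k$-norm of this function is $O(n^k|\lambda^n-1|)$, which tends to zero by \eqref{liouville}. The last assertion holds with $c_n=e^{\ii nf'(p_{11})}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fourfold}]
Write $g_n=F_n\circ\pi$ and $g_n'=F_n'\circ\pi'$. The same formulas define smooth functions $\tilde g_n$ on $\Omega$ and $\tilde g'_n$ on $\Omega'$, invariant under both groups. The functions $e_{ij},e'_{ij},\zeta$ embed $Y$, so the rational map from $X$ to $Y$ extends smoothly to $\Omega\cap\Omega'$. On this set, $\tilde g_n-\tilde g_n'$ is the pullback of $g_n-g_n'$.

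Take a smooth partition of unity $\{\beta,1-\beta\}$ subordinate to $\{\Omega,\Omega'\}$, with $\beta=0$ on $C_1'$. By averaging, assume that $\beta$ is invariant under $-1\in\Gm(\R)$. Put
\[
  u_n:=\beta\tilde g_n+(1-\beta)\tilde g'_n\in C^\infty(X)=\CS(X).
\]
Since $\xi\beta$ has compact support in $\Omega\cap\Omega'$, Lemma \ref{almost} implies that
\[
  \xi u_n=(\xi\beta)(\tilde g_n-\tilde g_n')\rightarrow0\quad\textrm{in }C^\infty(X).
\]
The map $\pi'$ takes the same value at $(0;\zeta)\in C_1'$ and at $(p_{11},\zeta)\in Y$. Hence $u_n=c_n\zeta^n$ on $C_1'$. By Lemma \ref{constant}, $\sup|u_n-h|\geq1$ whenever $\xi h=0$.

For $\Ga$, the coinvariant space is the cokernel of $\xi$ on $C^\infty(X)$. For $\Gm$, it is the cokernel of $\xi$ on the space of $(-1)$-invariant functions, which contains the $u_n$. In both cases Lemma \ref{range} applies.
\end{proof}

\section{Hausdorffness for affine Nash groups}

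We can now prove Theorem \ref{main1}. Proposition \ref{compact} shows that (a) implies (b), and Lemma \ref{summand} shows that (b) implies (c).

Assume that $G$ is not compact. By the theorem of Hrushovski and Pillay \cite{HP} (\cf \cite[Lemma 3.2 and Theorem 3.3]{FS}), there are an algebraic group $\mathsf G$ and a Nash homomorphism $G\rightarrow\mathsf G(\R)$ with finite kernel and open image. Then $\mathsf G(\R)$ is not compact. Chevalley's theorem (\cf \cite[Theorem 2.2]{FS}) gives a connected normal linear algebraic subgroup $\mathsf L$ of $\mathsf G^\circ$ such that $\mathsf G^\circ/\mathsf L$ is an abelian variety. The group $\mathsf L(\R)$ is cocompact in $\mathsf G(\R)$, and hence is not compact.

If $\mathsf L$ is not reductive, it contains a subgroup $\mathsf H\cong\Ga$, and every algebraic character of $\mathsf H$ is trivial. If $\mathsf L$ is reductive, it contains a subgroup $\mathsf H\cong\Gm$. This subgroup acts with determinant one on the Lie algebra $\mathfrak l$ of $\mathsf L$, and acts trivially on $\g/\mathfrak l$. In both cases $\det\mathrm{Ad}_\g$ is trivial on $\mathsf H$.

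Let $\mathsf X$ be as in Theorem \ref{fourfold}, and put $X':=(\mathsf G\times^{\mathsf H}\mathsf X)(\R)$. By Proposition \ref{induce}, this is the real locus of a smooth quasi-projective variety, hence an affine Nash manifold, and $\CS(X')_{\mathsf G(\R)}$ is not Hausdorff. By Lemma \ref{summand}, neither is $\CS(X')_G$. This finishes the proof of Theorem \ref{main1}.

\section{Realizations of differential systems}\label{secreal}

For an $m\times l$ matrix $P$ over $\oW_n\otimes\C$, define $\Coker P$ as before. Let $\Sol P$ be the space of $m$-tuples $T$ of distributions on $\R^n$ such that $T\circ P=0$. Both spaces depend only on the right module presented by $P$. Indeed, a module isomorphism is given by matrices of differential operators. So it induces a topological isomorphism on $\Coker$, and a support preserving bijection on $\Sol$. Separating real and imaginary parts turns $P$ into a matrix over $\oW_n$ which is equivalent over $\C$ to $P\oplus\bar P$. Thus we may use complex coefficients in our examples.

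\begin{lem}\label{higman}
Let $R$ be an algebra over a field, generated by $r_1,\dots,r_k$. Every finitely presented right $R$-module has a presentation matrix whose entries are linear combinations of $1,r_1,\dots,r_k$.
\end{lem}
\begin{proof}
Suppose that a relation contains a term $e\,r_ir$, where $e$ is a module generator and $r$ is a non-empty word. Adjoin a generator $e'$ and the relation $e'-e\,r_i$, and replace the term by $e'r$. This process terminates.
\end{proof}

The following is a more precise form of Theorem \ref{main3} (a).

\begin{prp}\label{exact}
Let $P$ be a matrix over $\oW_n$. There exist a solvable real linear algebraic group $G$ acting algebraically on a vector space $X=\R^n\times\R^{d-n}$, and a character $\chi:G\rightarrow\{\pm1\}$, with the following properties.

(a) $\CS(X)_{G,\chi}\cong\Coker P$ as topological vector spaces.

(b) There is a linear bijection from $\Sol P$ onto the space of $(G,\chi)$-equivariant distributions on $X$, which sends a solution with support $S$ to a distribution with support $S\times\{0\}$.

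(c) If $P$ does not involve $\partial_{x_1}$, then the function $x_1$ is $G$-invariant.
\end{prp}
\begin{proof}
By Lemma \ref{higman} we may assume that $P=B+A(x)$, where the entries $B_{ja}$ are constant vector fields on $\R^n$, and the $A_{ja}$ are polynomials of degree at most one ($1\leq j\leq m$, $1\leq a\leq l$). In case (c) we apply the lemma to the subalgebra generated by all $x_i$ and the $\partial_{x_i}$ with $i\geq2$, so that $B$ does not involve $\partial_{x_1}$.

Let $X$ have coordinates $(x,y,z,w,t)\in\R^n\times\R^m\times\R^m\times\R\times\R$, and put
\[
  \xi_a:=\sum_j\big(y_jB_{ja}+z_jA_{ja}(x)\,\partial_w\big).
\]
Let $I\subset\R[x,y,z,w]$ be the ideal generated by all $y_jy_k$, all $z_j-y_jw$, and $w^2$. It contains $y_jz_k$ and $z_jw$, and is therefore stable under the $\xi_a$. Give $x,y,z,w,t$ the weights $2,1,1,4,9$. Let $I_0$ be the space of elements of $I$ of weighted degree at most $8$. It generates $I$. The vector fields $\xi_a$ and $p\,\partial_t$ ($p\in I_0$) all lower the weighted degree. Hence they generate the Lie algebra of a unipotent algebraic group $N$ of polynomial automorphisms of $X$. This group is normalized by the torus $(\R^\times)^3$, which acts by
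\[
  (\alpha,\beta,c)\cdot(x,y,z,w,t):=(x,\alpha y,\alpha\beta z,\beta w,ct).
\]
Put $G:=(\{\pm1\}^2\times\R^\times)\ltimes N$ and $\chi:=\alpha\beta$. Then (c) is clear.

Let $\mathcal E$ stand for $\CS$ or $C_c^\infty$, and put
\[
  \mathcal Z:=\g\,\mathcal E(X)+\sum_{g\in G}(g-\chi(g))\,\mathcal E(X).
\]
In forming $\mathcal Z$, it suffices to use the Lie algebra generators $t\partial_t$, $p\,\partial_t$, $\xi_a$, and the three sign changes.

Functions which are odd in $t$ belong to $\mathcal Z$. If $F$ is even in $t$ and vanishes at $t=0$, then $F/t$ is odd, so it has a primitive in $\mathcal E(X)$ with respect to $t$. Thus $F\in t\partial_t\mathcal E(X)$. This shows that $t\,\mathcal E(X)\subset\mathcal Z$. Since $p\,\partial_t(tF)\equiv pF$ modulo $t\,\mathcal E(X)$, we get
\[
  J:=t\,\mathcal E(X)+I\,\mathcal E(X)\subset\mathcal Z.
\]
Conversely, $J$ contains the contributions of $t\partial_t$, of the $p\,\partial_t$, and of the sign change of $t$.

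The ideal $(t,I)$ contains all cubic monomials in $y,z,w,t$. So Taylor expansion along $\R^n\times\{0\}$ gives
\[
  \mathcal E(X)/J=\mathcal E(\R^n)\otimes\operatorname{span}\{1,\ w,\ y_j,\ y_jw\}.
\]
The other two sign changes remove exactly the components $1$, $w$ and $y_j$. The coefficients of the $y_jw$ are given by the map
\[
  r:\mathcal E(X)\rightarrow\mathcal E(\R^n)^m,\qquad r(F)_j:=\big((\partial_{y_j}\partial_w+\partial_{z_j})F\big)|_{\R^n\times\{0\}},
\]
and we have
\[
  r(\xi_aF)_j=P_{ja}\big((\partial_wF)|_{\R^n\times\{0\}}\big).
\]
Therefore $\mathcal Z=r^{-1}(P\,\mathcal E(\R^n)^l)$. The map $r$ is continuous and has a continuous linear section. Taking $\mathcal E=\CS$ proves (a). Taking $\mathcal E=C_c^\infty$ proves (b), the bijection being $T\mapsto T\circ r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3} (b)]
Let $h$ be a central variable, and let $R\subset\oW_n[h]$ be the real subalgebra generated by the $x_i$ and the $h\partial_{x_i}$. It contains $h=[h\partial_{x_1},x_1]$, and is free over $\R[h]$ on the monomials $x^\alpha(h\partial)^\beta$. So the substitution $h=-\ii$ identifies $R/(h^2+1)$ with $\oW_n\otimes\C$. The complex module presented by $P$ is thus a finitely presented $R$-module which is annihilated by $h^2+1$. By Lemma \ref{higman} it has an $m\times l$ presentation matrix
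\[
  P_h=hB+A(x),
\]
with $B$ and $A$ of the same form as in the last proof. Then $\Coker P\cong\Coker P_{-\ii}$, and there is a matrix $M_h$ over $R$ such that $P_hM_h=(h^2+1)\cdot1_m$.

Let $V$ have coordinates $(y,x_0,x,t,z)\in\R^m\times\R\times\R^n\times\R\times\R^m$. Consider the linear vector fields
\[
  \xi_a:=\sum_j\big(y_jB_{ja}+x_0A_{ja}(x/x_0)\,\partial_{z_j}\big),\qquad\theta_j:=y_j\partial_t-x_0\partial_{z_j},\qquad y_j\partial_{z_k}.
\]
They are strictly triangular for the three blocks $y$, $(x_0,x,t)$, $z$, and their brackets are combinations of the $y_j\partial_{z_k}$. So they span the Lie algebra $\n$ of a unipotent group $N\subset\GL(V)$ of class at most two. Take the Fourier transform in $(t,z)$, so that $\partial_t$ and $\partial_{z_j}$ become multiplication by $\ii\tau$ and $\ii\eta_j$. Define
\[
  r:\CS(V)\rightarrow\CS(\R^n)^m,\qquad r(F)_j:=-\ii\big((\partial_{y_j}+\partial_{\eta_j})F\big)|_{y=\eta=0,\ x_0=\tau=1}.
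\]
Then $r$ annihilates $\theta_jF$ and $y_j\eta_kF$, and $r(\xi_aF)_j$ is $(P_{-\ii})_{ja}$ applied to the restriction of $F$. Hence $r$ induces a continuous map $\CS(V)_N\rightarrow\Coker P_{-\ii}$.

Fix a test function $\kappa(y,\eta)$ with $\kappa(0)=1$. For a tuple $u$ of Schwartz functions of $(x_0,\tau,x)$ supported in $[\frac12,2]^2\times\R^n$, put $\tilde u:=\kappa(y,\eta)\,u(x_0,\tau,x/x_0)$. For an $m$-tuple put $\Lambda(u):=\sum_j\ii x_0\eta_j\tilde u_j$. From now on let $h$ be the function $(\ii x_0\tau)^{-1}$. Since $\theta_j=\ii(y_j\tau-x_0\eta_j)$, every $l$-tuple $u$ satisfies
\[
  \sum_a\xi_a\tilde u_a=\sum_j\Big(\frac{y_j}{x_0}\,\widetilde{(Bu)}_j+\ii x_0\eta_j\,\widetilde{(Au)}_j\Big)\equiv\Lambda(P_hu)\quad\textrm{modulo }\sum_j\theta_j\CS(V).
\]
Thus $\Lambda(P_hu)\in\n\,\CS(V)$. Fix a test function $\kappa_0(x_0,\tau)$ supported in $[\frac12,2]^2$ with $\kappa_0(1,1)=1$, and put $\iota(f):=\Lambda(\kappa_0f)$ for $f\in\CS(\R^n)^m$. Then $\iota$ is continuous and $r\circ\iota$ is the identity. On the support of $\kappa_0$ we have $h\neq\ii$. So for $f\in\CS(\R^n)^l$,
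\[
  \kappa_0P_{-\ii}f=P_h(\kappa_0f)-(h+\ii)\kappa_0Bf=P_h\Big(\kappa_0f-\frac{\kappa_0}{h-\ii}M_hBf\Big).
\]
Therefore $\iota$ descends to a continuous section $\Coker P_{-\ii}\rightarrow\CS(V)_N$.
\end{proof}

Both constructions are effective, and introduce only rational constants. This completes the proof of Theorem \ref{main3}.

\begin{proof}[Proof of Corollary \ref{main4}]
Put $P_0:=\partial_{x_2}-x_1(x_2^2-1)\in\oW_2$ and $\varphi(t):=t^3/3-t-2/3$. A smooth function annihilated by $P_0$ has the form $c(x_1)e^{x_1\varphi(x_2)}$. Hence $P_0$ is injective on $\CS(\R^2)$. On $[-2,0]$ the function $\varphi$ is negative, except that $\varphi(-1)=0$. Take $\kappa\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and put
\[
  u_n:=\kappa(x_1-n)\,\kappa(x_2+1)\,e^{x_1\varphi(x_2)}.
\]
Then $u_n(n,-1)=1$, while every Schwartz seminorm of $P_0u_n$ decays exponentially in $n$. By Lemma \ref{range}, $\Coker P_0$ is not Hausdorff. Now (a) follows from Theorem \ref{main3} (b).

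Let $p$ be a polynomial in $k$ variables with integer coefficients. On $\R^2\times\C^k$, put $D_j:=z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j}$, and consider the row matrix
\[
  P:=\big(P_0,\ |z_1|^2-1,\dots,|z_k|^2-1,\ p(D_1,\dots,D_k)\big).
\]
The middle entries restrict everything to $\R^2\times\T^k$, where the last entry multiplies the Fourier coefficient of index $\nu\in\Z^k$ by $p(\nu)$. If $p$ has no integral zero, then $\Coker P$ and $\Sol P$ both vanish. Otherwise $\Coker P_0$ is a topological direct summand of $\Coker P$. In this case $\Sol P\neq0$, since $f\mapsto\int f(0,x_2)\,dx_2$ belongs to $\Sol P_0$. Thus (b) follows from Proposition \ref{exact} and the unsolvability of Hilbert's tenth problem \cite{Ma}.
\end{proof}

\section{The localization principle}

By Proposition \ref{exact}, Theorem \ref{main2} is a consequence of the following result.

\begin{thm}\label{system}
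There is a matrix $P$ of differential operators on some $\R^n$, with polynomial coefficients over $\Q(\ii)$ and with no derivative in the first coordinate $s$, such that $\Sol P$ has a non-zero compactly supported element, but has no non-zero element supported in a hyperplane $s=s_0$.
\end{thm}

We first find an infinite system with this behavior, and then encode it by a finite one.

Define intervals $I_a=[l_a,r_a]$ for $a\geq1$ as follows: $I_1=[0,1]$, $l_{2a}=l_a$, $r_{2a+1}=r_a$, and $I_a$ has length $3^{-k^2}$ when $2^k\leq a<2^{k+1}$. Let
\[
  C:=\bigcap_{k\geq0}\ \bigcup_{2^k\leq a<2^{k+1}}I_a
\]
be the resulting Cantor set. It contains all $l_a$ and $r_b$, and $l_a\neq r_b$ for all $a,b$. Put
\[
  q_0(s):=1+s(s-1),\qquad q_c(s):=1+(s-r_{2c})(l_{2c+1}-s)\quad(c\geq1).
\]
All $q_c$ are non-negative on $[0,1]$, and $C=\{s\in\R\mid q_c(s)\leq1\textrm{ for all }c\geq0\}$.

Consider the following equations for a family $(u_{a,b,c,j})$ indexed by $\Z^4$. We require that $u_{a,b,c,j}=0$ if some index is negative, and that for $a,b,c,j\geq0$,
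\begin{gather}
  u_{a,b,c,0}=u_{a,b,0,0},\qquad u_{a,b,c,j+1}=q_c(s)\,u_{a,b,c,j},\label{e1}\\
  u_{0,b,0,0}=(s-l_a)\,u_{a,b,0,0}\quad\textrm{if }a\geq1,\label{e2}\\
  u_{a,0,0,0}=(s-r_b)\,u_{a,b,0,0}\quad\textrm{if }b\geq1.\label{e3}
\end{gather}
Denote this system by $(\ast)$. A family $(u_\alpha)$ of distributions on $\R$, indexed by a lattice, will be called moderate if there is $M>0$ such that
\[
  |u_\alpha(\varphi)|\leq M(1+|\alpha|)^M\,\|\varphi\|_{C^2[0,1]}\qquad\textrm{for all }\alpha\textrm{ and }\varphi.
\]

\begin{lem}\label{infinite}
(a) For each $s_0\in\R$, the system $(\ast)$ with $s=s_0$ has no non-zero scalar solution of polynomial growth.

(b) The system $(\ast)$ has a non-zero moderate solution in distributions of $s$.
\end{lem}
\begin{proof}
For (a), by \eqref{e1} it suffices to show that all $u_{a,b,0,0}$ vanish. If $s_0\notin C$, then $q_c(s_0)>1$ for some $c$, and this follows from \eqref{e1} and the growth condition. Suppose that $s_0\in C$, and that $s_0$ is none of the $l_a$. For each $k$ there is $a<2^{k+1}$ with $|s_0-l_a|\leq3^{-k^2}$. For fixed $b$, \eqref{e2} gives $u_{0,b,0,0}=O(3^{-k^2}2^{Mk})$ with $M$ independent of $k$. Hence $u_{0,b,0,0}=0$, and then $u_{a,b,0,0}=0$ by \eqref{e2} again. If $s_0$ is one of the $l_a$, then it is none of the $r_b$, and we argue in the same way with \eqref{e3}.

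For (b), let $\Delta_{a,b}$ be the divided difference functional at the points $0,l_a,r_b$, counted with multiplicity. Here $l_a$ is omitted if $a=0$, and $r_b$ is omitted if $b=0$. Then $\Delta_{a,b}$ is supported in $C$, and $|\Delta_{a,b}(\varphi)|\leq\|\varphi\|_{C^2[0,1]}$. Multiplication by $s-l_a$ or $s-r_b$ deletes the corresponding point. Thus
\[
  u_{a,b,c,j}:=q_c^j\,\Delta_{a,b}\qquad(a,b,c,j\geq0)
\]
solves $(\ast)$, and $u_{0,0,0,0}$ is the Dirac measure at $0$.

Take a smooth function $\kappa$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The $C^2$-norm of $\psi_j(t):=t^j\kappa(j(t-1))$ on $[0,\infty)$ is $O(1+j^2)$. The function $\psi_j\circ q_c$ agrees with $q_c^j$ near $C$, and the $q_c$ are bounded in $C^2[0,1]$. Hence the solution is moderate.
\end{proof}

The next lemma allows us to impose an equation only at the zeros of a polynomial. For each integer $\nu\geq0$, define an operator on the circle, with angular coordinate $\theta$, by
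\[
  L_\nu:=\sin^3\theta\,\partial_\theta+\cos\theta+3\nu(1-\partial_\theta^2).
\]

\begin{lem}\label{switch}
Every $L_\nu$ is injective on distributions. The equation $L_0z=1$ has no distribution solution. For $\nu\geq1$ the equation $L_\nu z=1$ has a solution $z_\nu$, and these solutions are bounded in $L^2(\T)$.
\end{lem}
\begin{proof}
For $\nu\geq1$ the operator is elliptic, and
\[
  \operatorname{Re}\langle L_\nu z,z\rangle\geq3(\|z\|^2+\|z'\|^2)-\|z'\|\,\|z\|-\|z\|^2\geq\|z\|^2+\|z'\|^2.
\]
The assertions for $\nu\geq1$ follow from the Lax--Milgram theorem.

Suppose that $L_0z=0$. On each of the two arcs where $\sin\theta\neq0$, the distribution $z$ is a multiple of $\exp(1/(2\sin^2\theta))$. This positive function grows faster than every power at the ends of the arc, so it does not extend to a distribution on the circle. Hence $z$ is supported in $\{0,\pi\}$. On such distributions $\sin^3\theta\,\partial_\theta$ lowers the order, while $\cos\theta$ preserves it. Thus $z=0$.

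Finally, extend the function $\sin^{-3}\theta\,\exp(-1/(2\sin^2\theta))$ on $(0,\pi)$ by zero. The result is smooth, is annihilated by the transpose of $L_0$, and has positive integral. So $1$ is not in the image of $L_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{system}]
After clearing denominators, $(\ast)$ consists of the equations
\[
  k_0u_\alpha=(k_1+k_2s+k_3s^2)\,u_\beta,\qquad(\alpha,\beta,k)\in\mathcal R,
\]
for a recursively enumerable set $\mathcal R\subset\Z^4\times\Z^4\times\Z^4$. The theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma} says that every such set is Diophantine. Namely, there are $e\geq0$ and a polynomial $p$ with integer coefficients such that $(\alpha,\beta,k)\in\mathcal R$ if and only if $p(\alpha,\beta,k,\omega)=0$ for some $\omega\in\Z^e$.

Take four unknown distributions $U,U',Z,Z'$ on $\R\times\T^{12+e}\times\T$, where the first coordinate is $s$ and the last is $\theta$. Index their Fourier coefficients along $\T^{12+e}$ by $\sigma=(\alpha,\beta,k,\omega)$. We require that $U$ and $U'$ are independent of $\theta$, that $U_\sigma$ depends on $\sigma$ only through $\alpha$, that $U'_\sigma$ depends on $\sigma$ only through $\beta$, and that
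\begin{align}
  L_{|\alpha-\beta|^2}\,Z_\sigma&=U_\sigma-U'_\sigma,\label{f1}\\
  L_{p(\sigma)^2}\,Z'_\sigma&=k_0U_\sigma-(k_1+k_2s+k_3s^2)\,U'_\sigma.\label{f2}
\end{align}
A shift of $\sigma$ is multiplication by a coordinate of the torus. Multiplication by a polynomial in $\sigma$ is a polynomial in the rotation vector fields. So these conditions form a finite system of differential equations. Embed each circle in $\C=\R^2$, and require that the equations of the circles annihilate all four unknowns. After transposing, the system takes the form $T\circ P=0$, where $P$ has polynomial coefficients over $\Q(\ii)$ and does not involve $\partial_s$.

Let $(u_\alpha)$ be as in Lemma \ref{infinite} (b), and put $U_\sigma:=u_\alpha$ and $U'_\sigma:=u_\beta$. In \eqref{f1} and \eqref{f2}, the right hand side vanishes whenever the index $\nu$ of the operator $L_\nu$ is zero. In that case define $Z_\sigma$ or $Z'_\sigma$ to be zero. Otherwise define it to be the tensor product of the right hand side with $z_\nu$. By moderateness and Lemma \ref{switch}, the four Fourier series converge to distributions supported in $0\leq s\leq1$. This is a non-zero compactly supported solution.

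Now suppose that a non-zero solution is supported in $s=s_0$. It has compact support, and hence finite order. Multiplying it by a suitable power of $s-s_0$, we get a non-zero solution which is annihilated by $s-s_0$. This is the tensor product of the Dirac measure at $s_0$ with a non-zero solution $(U,U',Z,Z')$, on the torus, of the system specialized at $s=s_0$. Then $U_\sigma=u_\alpha$ and $U'_\sigma=u'_\beta$ for scalar families $u,u'$ of polynomial growth.

Since the image of $L_0$ contains no non-zero constant, \eqref{f1} implies that $u=u'$, and then \eqref{f2} implies that $u$ solves $(\ast)$ at $s=s_0$. By Lemma \ref{infinite} (a), $U=U'=0$. The injectivity of the $L_\nu$ now gives $Z=Z'=0$, which is a contradiction.
\end{proof}

This finishes the proof of Theorem \ref{main2}. The invariant map $s$ is affine, so reductivity cannot be omitted from \cite[Theorem 4.0.1]{AG2}.

We remark that affineness of the map cannot be omitted either. In the proof of Proposition \ref{exact}, the formula for $r$ shows that the larger group $\mathsf G^+(\R)$, where $\mathsf G^+:=\Gm^3\ltimes\mathsf N$, acts on all $(G,\chi)$-equivariant distributions by one character. This character and the modular character both factor through the torus. Embed $\mathsf G^+$ in a reductive group $\mathsf M:=\GL_k\times\Gm^3$, by a faithful representation and the projection to $\Gm^3$. As $\mathsf G^+$ is split solvable, $\mathsf M\times^{\mathsf G^+}\mathbb A^d$ is a smooth variety with real locus $\mathsf M(\R)\times^{\mathsf G^+(\R)}\R^d$, and $s$ extends to an invariant function on it. Frobenius reciprocity \cite[Theorem 2.5.7]{AG2} is compatible with supports. Hence, for a suitable character of $\mathsf M(\R)$, this real locus carries a non-zero equivariant distribution, although no fibre of $s$ supports one.

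\end{document}
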